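\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{mathpazo}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{Rk}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\begin{document}

\title{A dynamical Bloch-Ochiai theorem}
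\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Phi=(f_1,\ldots,f_n)$ act on $(\PP^1)^n$ by rational functions of degree at least two, none conjugate to a power, Chebyshev or Latt\`es map, and let $X$ be any subvariety. We show that, for $m$ large in terms of $\Phi$ and the degree of $X$, the map $\Phi^{\circ m}$ carries every entire curve in $(\Phi^{\circ m})^{-1}(X)$ into a product of points and periodic curves contained in $X$. We prove the corresponding height bound over function fields. Thus, unless $X$ splits off a periodic curve, its high iterated preimages satisfy the conclusions of the Green-Griffiths-Lang and geometric Bombieri-Lang conjectures. As an application we solve the higher rank dynamical Mordell-Lang problem for the orbits of points $a_i$ under such maps $f_i$ whenever no pair $(f_i,a_i)$ can be defined over $\Qbar$.
\end{abstract}

\maketitle

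\section{Introduction}

We start from the higher rank dynamical Mordell-Lang problem for split maps, a case of a question of Ghioca, Tucker and Zieve~\cite{GTZ}.

\begin{question}
\label{HR}
Let $f_1,\ldots,f_n\in\CC(z)$ have degree at least two, let $a_1,\ldots,a_n\in\PP^1(\CC)$, and let $X\subseteq(\PP^1)^n$ be a closed subvariety. Is
$$S(X):=\{(m_1,\ldots,m_n)\in\NN^n:(f_1^{\circ m_1}(a_1),\ldots,f_n^{\circ m_n}(a_n))\in X\}$$
a finite union of cosets of submonoids of $\NN^n$?
\end{question}

The answer is yes for polynomials when $X$ is a line~\cite{GTZ}, and for rational functions when $X$ is the diagonal of $\PP^1\times\PP^1$~\cite{Pa26}. Those proofs apply the theorems of Siegel and Faltings to the iterated preimages of $X$ and so are confined to curves. The cyclic problem, with $m_1=\cdots=m_n$, has advanced much further. See~\cite{BGT,XYZ,ZY} and the list of known cases in~\cite{GmA}, which credits products of projective curves to Mishra. With several exponents, however, analytic interpolation of the orbits no longer yields finiteness. For $X$ of higher dimension Scanlon treated a single orbit converging to a superattracting point~\cite{Sc08}. In~\cite{Sc} he proposed to interpolate real orbits o-minimally and to bound $S(X)$, outside an algebraic part, by the Pila-Wilkie theorem.

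In higher dimension the natural replacement for Faltings's theorem is Lang's conjecture for the iterated preimages of $X$. We prove its complex analytic and function field forms. Call a rational function \emph{non-exceptional} if it has degree $d\geq2$ and is not conjugate to $z^{\pm d}$, to $\pm$ a Chebyshev polynomial, or to a Latt\`es map. A \emph{periodic curve} is an irreducible curve $Y\subseteq(\PP^1)^I$, for some $I\subseteq\{1,\ldots,n\}$, which has no constant coordinate and is preserved by $(f_i^{\circ\ell_i})_{i\in I}$ for some positive integers $\ell_i$. A \emph{special variety} is a product $\{b\}\times Y_1\times\cdots\times Y_s$ of a point and periodic curves, relative to a partition of the coordinates. Varieties of this shape are familiar from the description of invariant varieties in~\cite{MS}.

Suppose that the $f_i$ are non-exceptional and put $\Phi=(f_1,\ldots,f_n)$. Theorem~\ref{main} provides one integer $m$, depending only on $\Phi$ and the degree of $X$, with the following properties.
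\begin{itemize}
\item Every entire curve in $X$ which lifts through $\Phi^{\circ m}$ lies in a special subvariety of $X$.
\item Over a complex function field $L$, every point of $X$ with an $L$-rational preimage under $\Phi^{\circ m}$ lies in a special subvariety of $X$ whose constant part $b$ has height bounded linearly by the height of $X$ and the normalized genus of $L$. The maps need not be isotrivial.
\end{itemize}
These are dynamical counterparts of the theorem of Bloch, Ochiai and Kawamata on subvarieties of abelian varieties~\cite{Oc,Ka}. They give the Green-Griffiths-Lang and geometric Bombieri-Lang properties for the iterated preimages (Corollary~\ref{lang}), for example for the hypersurfaces
$$f_1^{\circ m}(x_1)+\cdots+f_n^{\circ m}(x_n)=0\qquad(n\geq3,\ m\text{ large}).$$
No genericity or smoothness is assumed and, in contrast to the cases of the geometric Bombieri-Lang conjecture proved by Xie, Yuan and Gao (see~\cite{Xie}), no map to an abelian variety is needed. For curves, results in this direction are due to Pakovich~\cite{Pa20}. In Theorem~\ref{orbits} we deduce a positive answer to Question~\ref{HR}, for all $X$ and non-exceptional maps of any degrees, provided that no $(f_i,a_i)$ is conjugate to a pair defined over $\Qbar$. We do not settle the question over number fields.

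As in Bloch's method, we work with jets. If $u=f^{\circ m}(z)$, then the derivatives of $z$ have much smaller height than $u$. Given a differential relation between $u$ and the other coordinates, we measure the degree of the variety traced out by the jets of their $m$-th preimages. A non-exceptional map has iterates with fibres containing points of different multiplicities. Moving divisors between such points, we show that this degree gains a factor $\sqrt{\deg f^{\circ m}}$ each time some more derivatives are included. But the degree is bounded by a power of $\deg f^{\circ m}$ whose exponent does not depend on the number of derivatives. Section~\ref{heights} sets up the heights and degrees, Section~\ref{ram} contains what we need about a single map, and Section~\ref{mainsec} gives the proofs.

\section{Heights and degrees}
\label{heights}

Let $k$ be an algebraically closed field of characteristic zero, $F\supseteq k$ a field, and $\delta$ a derivation of $F$ with $\delta(k)\subseteq k$. We write $x'=\delta x$ and $x^{(j)}=\delta^jx$.

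\begin{Def}
A \emph{height} on $F$ is a function $h:F\to[0,\infty]$ such that
\begin{enumerate}
\item[(H1)] $h(Q(x_1,\ldots,x_s))\leq\sum_i\deg_{X_i}(Q)\,h(x_i)$ for $Q\in k[X_1,\ldots,X_s]$ and $x_i$ of finite height;
\item[(H2)] $h(g(x))=\deg(g)\,h(x)$ for $g\in k(X)\smallsetminus k$ and $x\in F\smallsetminus k$;
\item[(H3)] $h(x')\leq2h(x)$, and $h(x)=0$ if $x'=0$.
\end{enumerate}
The elements of height zero form a differential subfield $F^0\supseteq k$.
\end{Def}

Our heights will be limits of normalized Weil heights or Nevanlinna characteristics.

\begin{notation}
Let $E/k$ be finitely generated of transcendence degree $r$. For an $r$-tuple $B$ from $E$, put $[B]=[E:k(B)]$ if $B$ is algebraically independent, and $[B]=0$ otherwise. For finite $T\subseteq E$ let $\Delta(T)=\Delta_E(T)$ be the largest $[B]$ with $B$ taken from $T$. If $r=0$, this is $1$.

If $A$ is an algebraically independent $(r-1)$-tuple, then $E/k(A)$ is a function field in one variable. We regard its places as valuations $w$ with value group $\ZZ$, with residue field $E_w$ and degree $\deg w=[E_w:k(A)]$. Writing $w^+=\max(w,0)$, we have
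\begin{equation}
\label{degree}
[A,x]=\sum_w w^+(x)\deg w=\sum_w w^+(1/x)\deg w\qquad(x\in E^\times).
\end{equation}
We say that $x$ has \emph{complexity at most $\nu$ over $T$} if $Q(x,T)=0$ for a polynomial $Q$ over $k$, of total degree at most $\nu$, with $Q(X,T)\neq0$ in $E[X]$.
\end{notation}

\begin{lem}
\label{compare}
If $x$ has complexity at most $\nu$ over $T$, then $[A,x]\leq\nu\sum_{t\in T}[A,t]$ for every $(r-1)$-tuple $A$. Hence $\Delta(T\cup\{x\})\leq(1+\nu|T|)\Delta(T)$.
\end{lem}

\begin{proof}
Write $Q(X,T)=\sum q_jX^j$, with leading coefficient $q$. At a place $w$ of $E/k(A)$, the order of the pole of $x$ is at most $w(q)-\min_jw(q_j)$. Moreover $-\min_j w(q_j)$ is at most $\nu$ times the sum of the orders of the poles of the $t\in T$. Sum over $w$, using $\sum w(q)\deg w=0$.
\end{proof}

The next lemma is an elementary form of the height bound which comes from Siu's bigness criterion (compare~\cite{Hab}).

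\begin{lem}
\label{siu}
Suppose $E\subseteq F$ and $r\geq1$. If $x\in E$ and the members of a transcendence basis $B$ of $E$ have finite height, then
$$[B]\,h(x)\leq2r\sum_{b\in B}[B\smallsetminus b,x]\,h(b).$$
\end{lem}

\begin{proof}
Assume $x\neq0$. Let $Q(x,b_1,\ldots,b_r)=0$ be the irreducible relation, of degree $e_0$ in $x$ and $e_j$ in $b_j$. Then $e_j/e_0=[B\smallsetminus b_j,x]/[B]$. For $M\geq1$ set $L_j=\lfloor rMe_j/e_0\rfloor$ and $\Pi=\prod(L_j+1)$. The polynomials in $x$ and $B$ of degree less than $e_0$ in $x$ and at most $L_j$ in $b_j$ form a subspace $U\subseteq E$ of dimension $e_0\Pi$. Discounting the multiples of $Q$, we find
\begin{align*}
\dim(U+x^MU)&\leq(e_0+M)\Pi-M\prod_j\max(L_j+1-e_j,0)\\
&\leq e_0\Pi+M\Pi\sum_j\frac{e_j}{L_j+1}<2e_0\Pi.
\end{align*}
So $x^M$ is a quotient of two nonzero elements of $U$, and
$$Mh(x)\leq2e_0h(x)+2\sum L_jh(b_j).$$
Divide by $M$ and let $M\to\infty$.
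\end{proof}

\begin{lem}
\label{euler}
Let $\delta$ be a derivation of $E$ preserving $k$ and $w$ a place of $E/k(A)$. Then $\delta$ is continuous for $w$. If $\mu\geq0$ and $w(b')\geq-\mu$ for all $b\in A$, then $\min(w(x'/x),-\mu)$ takes the same value for all $x\in E^\times$ with $w(x)\neq0$.
\end{lem}

\begin{proof}
Write the completion as $E_w((\pi))$ with $\pi\in E$. Let $\delta_0$ be the derivation of $E_w$ which agrees with $\delta$ on $k$ and kills $A$, and let $\partial_b$ be the partial derivatives for $b\in A$. Let these act on Laurent series coefficientwise, so that they do not lower valuations. Then
$$\delta=\delta_0+\sum b'\partial_b+\pi'\partial_\pi$$
on $k(A,\pi)$, and hence on $E$. This gives continuity, and also
$$x'/x=(\pi'/\pi)(w(x)+O(\pi))+O(\pi^{-\mu}),$$
from which the second assertion follows.
\end{proof}

\section{Ramification}
\label{ram}

In this section $f\in k(z)$ is non-exceptional of degree $d$, and $P$ is its postcritical set, the union of the forward orbits of the critical values. A \emph{history} of $u$ is a sequence $(z_m)_{m\geq0}$ with $z_0=u$ and $f(z_{m+1})=z_m$.

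Call $p\in\PP^1(k)$ \emph{ordinary} if its backward orbit is infinite. The other points, at most two in number, form a totally invariant subset of $P$. For ordinary $p$ the size of $f^{-m}(p)$ tends to infinity. The size of $P\cap f^{-m}(p)$ stays bounded, because $f^{\circ m}$ is injective on every infinite forward orbit.

\begin{lem}
\label{uneven}
There are $i\geq1$ and points $c_0,q_0\notin P$ in one fibre of $f^{\circ i}$ at which the local degrees $e$ and $\eps$ of $f^{\circ i}$ satisfy $e>\eps$. If $P$ is infinite, we may take $\eps=1$.
\end{lem}

\begin{proof}
Suppose that $P$ is infinite and choose five ordinary points of $P$. The local degrees of $f^{\circ m}$ at its critical points add up to less than $4d^m$. So one of the five points, say $p$, has more than $d^m/5$ unramified preimages for infinitely many $m$. For large such $m$, one of these is outside $P$. As $p$ is a forward image of an ordinary critical point, $f^{-m}(p)\smallsetminus P$ also contains a critical point of $f^{\circ m}$ for all large $m$.

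Suppose that $P$ is finite and the lemma fails. For ordinary $p$, the local degree of $f^{\circ i}$ at a point of $f^{-i}(p)\smallsetminus P$ then depends only on $p$. Call it $\nu(p)$, and put $\nu=\infty$ at the remaining points. We have $\nu=1$ off $P$ and $\nu(f(x))=\deg_x(f)\,\nu(x)$ everywhere. Thus $f$ is a self-covering of an orbifold, so it is exceptional~\cite[\S9]{DH}.
\end{proof}

\begin{lem}
\label{commutator}
Let $u$ be transcendental over $k$, let $\Omega$ be the field generated over $k$ by all its iterated preimages, and let $H$ be an open normal subgroup of $G=\operatorname{Gal}(\Omega/k(u))$. Let $M$ be the closure of $[H,H]$. There is $\eta>0$ such that, for all $m$, the orbits of $M$ on $f^{-m}(u)$ have size at least $\eta d^m$.
\end{lem}

\begin{proof}
The iterated preimages form a tree, and $G$ is transitive on the profinite space of histories. Let $\cB$ be the quotient of this space by $M$. It is a finite union of open $H$-orbits, each a torsor under a profinite abelian group. If $\tau\in G$ fixes a point of one of these orbits, then its fixed set there is a coset of a closed subgroup which depends only on the orbit and on $\tau H$. Only finitely many subgroups arise in this way. Intersecting the open ones, we obtain a finite partition of $\cB$ into open sets such that an element of $G$ which fixes pointwise a nonempty open subset of a part fixes that whole part. Choose $j$ such that the histories through any one vertex of level $j$ map into a single part.

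Take $i,c_0,q_0,e,\eps$ from Lemma~\ref{uneven}. Put $p_0=f^{\circ i}(c_0)$ and let $l$ be the local degree of $f^{\circ j}$ at $p_0$. Fix a place of $\Omega$ above $u=f^{\circ j}(p_0)$ and a topological generator $\sigma$ of its inertia group. The fibres of reduction on $f^{-m}(u)$ are the orbits of $\sigma$, and their sizes are the local degrees of $f^{\circ m}$. Choose a vertex $v$ of level $j$ reducing to $p_0$, and vertices $v_c,v_q$ of level $j+i$ above $v$ reducing to $c_0,q_0$.

Put $\tau=\sigma^{l\eps}$. Since $q_0\notin P$, this element fixes every history through $v_q$. By the choice of $j$, we have $\tau z\in Mz$ for every vertex $z$ above $v$. If $z$ is above $v_c$, then $\tau z\neq z$, because the $\sigma$-orbit of $z$ has size $le$.

For a vertex $z$ of level $m\geq i+j$ write $k(z)\cap\Omega^M=k(R(z))$. As $M$ is normal in $G$, the rational function $R$ is constant on each $M$-orbit of level $m$, and $\deg R$ is the common size of these orbits. For $z$ above $v_c$, the distinct points $z$ and $\tau z$ have the same reduction and the same image under $R$. That reduction is therefore a critical point of $R$. These reductions fill out $f^{-(m-i-j)}(c_0)$, so $2\deg R-2\geq d^{m-i-j}$.
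\end{proof}

\begin{lem}
\label{disjoint}
Let $v_1,\ldots,v_s$ be algebraically independent over $k$, let $\Omega_j$ be the algebraic closure of $k(v_j)$, and let $u\notin k$ belong to no $\Omega_j$. If $E$ is finitely generated over $k\Omega_1\cdots\Omega_s(u)$ and $(z_m)$ is a history of $u$, then $[E(z_{m+1}):E(z_m)]=d$ for all large $m$.
\end{lem}

\begin{proof}
Put $L=k\Omega_1\cdots\Omega_s$. The algebraic closure of $L(u)$ in $E$ is finite over $L(u)$, so it suffices to bound $[L(z_m):L(u)]/d^m$ from below. This is clear if $u$ is transcendental over $L$.

Otherwise, number the $v_j$ so that $u$ is transcendental over $k(v_2,\ldots,v_s)$. In the absolute Galois group of $k(u,v_1,\ldots,v_s)$, consider the normal subgroups $N_1$ and $N_2$ fixing $\Omega_1$ and $\Omega_2\cdots\Omega_s$ respectively. Since $u$ is transcendental over each of these two fields, both subgroups have open image in the group $G$ of Lemma~\ref{commutator}. The image of $N_1\cap N_2\supseteq[N_1,N_2]$ therefore contains the closure of $[H,H]$ for some open normal $H$. As $N_1\cap N_2$ fixes $L(u)$, that lemma gives the bound.
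\end{proof}

If $u=g(z)$ with $g\in k(Z)$ nonconstant and $z\in F\smallsetminus k$, then
\begin{equation}
\label{chain}
u'=(\partial g)(z)\,z'+g^\delta(z),
\end{equation}
where $\partial=d/dZ$ and $g\mapsto g^\delta$ is the derivation extending $\delta|_k$ which kills $Z$.

\begin{lem}
\label{firstorder}
Let $h$ be a height on $F$. Suppose that $P$ is infinite, that $u$ has a history $(z_m)$ in $F$, and that $0<h(u)<\infty$. Then $u$ and $u'$ are algebraically independent over $k$.
\end{lem}

\begin{proof}
Suppose not. By~\eqref{chain}, $E_m:=k(z_m,z_m')$ equals $E_0(z_m)$, so $[E_m:k(z_m)]$ does not increase with $m$. Replacing $u$ by some $z_m$, we may assume that it is a constant $\nu$. Then $E_0$ and $k(z_m)$ are linearly disjoint over $k(u)$. By Lemma~\ref{siu} and (H3), the function $z_m'$ has at most $4\nu$ poles on $E_m$.

Let $p\neq\infty$ be an ordinary point of $P$ and $w$ a place of $E_0$ above $u=p$. The number of critical points of $g=f^{\circ m}$ above $p$ tends to infinity. So $w$ extends to a place of some $E_m$ at which $z_m$ reduces to a finite critical point $c$ of $g$ and $z_m'$ is finite. By~\eqref{chain}, the value of $u'$ at $w$ is $g^\delta(c)=p'$. As $u'$ separates the $\nu$ places in almost every fibre of $u$, we get $\nu=1$. Thus $u'=R(u)$, where $R(p)=p'$ for almost all $p\in P$. The same reasoning gives $z_1'=R(z_1)$, with the same $R$.

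Say that $\delta$ has a pole of order $s>0$ at a place $w$ of $k(u)$ if $w(\pi'/\pi)=-s-1$ for a uniformizer $\pi$. At a place of $k(z_1)$ above $w$ with ramification index $l$, it then has a pole of order $l(s+1)-1\geq ls$, by Lemma~\ref{euler}. So the total order of the poles on $k(z_1)$ is at least $d$ times that on $k(u)$. These differential fields are isomorphic, so there are no poles.

Now let $\tilde u$ be a coordinate taking the values $0,1,\infty$ at three points with $R(p)=p'$. The derivation preserves the maximal ideals at these points. Hence $\tilde u'$ is a polynomial in $\tilde u$ of degree at most one which vanishes at $0$ and $1$. So $\tilde u'=0$ and $h(u)=h(\tilde u)=0$, a contradiction.
\end{proof}

The last lemma of this section lets us pass between two points of a fibre without losing information about jets. What matters is that the functions $R_j$ do not depend on $g$, $c$ or $q$.

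\begin{lem}
\label{transfer}
Given integers $e>\eps\geq1$ and $a\geq1$, there are an integer $a^*>a$ and functions $R_1,\ldots,R_a\in\QQ(Z_1,\ldots,Z_{a^*})$ with the following property.

Let $g\in k(Z)$ have local degrees $e$ and $\eps$ at points $c,q\in k$ with $g(c)=g(q)$. If $\eps>1$, assume that $g,c,q$ are defined over $\Qbar$. Let $\cE\supseteq k$ be complete for a discrete valuation $w$ trivial on $k$, with a continuous derivation extending $\delta|_k$. Let $z\in\cE$ and $x=z-c$ satisfy
$$w(x)>0,\qquad w(x')=0,\qquad w(x^{(j)})\geq0\quad(j\leq a^*),$$
and suppose that $x$ and $x'$ are $\eps$-th powers in $\cE$. Then there is $\tilde z\in\cE$ with $g(\tilde z)=g(z)$ such that
\begin{enumerate}
\item $w(\tilde z-q)$ and $w(\tilde z'-q')$ are at least $w(x)/\eps$;
\item each $\rho_j=R_j(\tilde z',\ldots,\tilde z^{(a^*)})$ is defined and integral, and the residue of $z^{(j)}$ has complexity bounded in terms of $a$ and $e$ over the residues of $\rho_j,z',\ldots,z^{(j-1)}$.
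\end{enumerate}
\end{lem}

\begin{proof}
Take a Puiseux branch $\tilde z=q+\sum_{l\geq e}\gamma_lx^{l/\eps}$ of $g(\tilde z)=g(c+x)$. Here $\gamma_e\neq0$, and (1) is immediate. Write $x_j$ for $x^{(j)}$.

If $\eps=1$, take $R_j=Z_{e+j-1}$. Modulo $x$, we have $\rho_1\equiv q^{(e)}+e!\gamma_ex_1^e$. For $j>1$, the element $\rho_j$ is congruent to a nonzero multiple of $x_1^{e-1}x_j$ plus a polynomial over $k$ in $x_1,\ldots,x_{j-1}$ of degree less than $e+j$. This gives (2).

If $\eps>1$, the $\gamma_l$ are in $\Qbar$. We first compute formally in $\cA((x^{1/\eps}))$, where $\cA=\Qbar[x_1^{\pm1/\eps},x_2,x_3,\ldots]$, $\delta x=x_1$ and $\delta x_j=x_{j+1}$. Since $x_1$ is a unit, there is $t=x/x_1+\cdots$ in $\cA[[x]]$ with $t'=1$. With $x_0=x$, the series $X_j=\sum_l(-t)^lx_{j+l}/l!$ satisfy $X_j'=0$ and $X_j\equiv x_j\pmod x$. A nonzero series of positive order has nonzero derivative, so $X_0=0$, and Taylor's formula reads $x=\sum_{j\geq1}X_jt^j/j!$. Putting $\lambda=e/\eps$, we get
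$$\tilde z=q+\sum_{\mu\geq\lambda}C_\mu t^\mu,\qquad \mu\in\eps^{-1}\ZZ,\quad C_\mu'=0.$$
Here $C_\lambda=\gamma_eX_1^\lambda$. For $j>1$, the coefficient $C_{\lambda+j-1}$ is $\gamma_e\lambda X_1^{\lambda-1}X_j/j!$ plus a polynomial of bounded degree in $X_1^{\pm1/\eps},X_2,\ldots,X_{j-1}$.

We recover these coefficients by universal formulas. The element $\tau=(\lambda-1)\tilde z'/\tilde z''$ is $t(1+O(t^{1/\eps}))$. Whenever $\tau=t(1+O(t^\mu))$ with $\mu>0$, we have
$$\tau\Bigl(1-\frac{\tau'-1}{1+\mu}\Bigr)=t\bigl(1+O(t^{\mu+1/\eps})\bigr).$$
Repeating this correction, we reach $\tau=t(1+O(t^a))$. For $1\leq j\leq a$ and $\mu=\lambda+j-1$, put
$$\rho_j=\tau^{-\eps\mu}\Bigl(\prod_{0\leq l<\eps\mu}(\tau\delta-l/\eps)\ \tilde z\Bigr)^{\eps}.$$
This is a rational function over $\QQ$ of $\tilde z',\ldots,\tilde z^{(a^*)}$ for some $a^*$, and it depends only on $j,a,e,\eps$. Replacing $\tau\delta$ by $t\delta$ changes the expression in parentheses by $O(t^{\lambda+a})$. So $\rho_j$ is a power series in $x^{1/\eps}$ whose constant term is a nonzero rational multiple of that of $C_\mu^\eps$. Clearing denominators and taking the product over the conjugates of $x_1^{1/\eps}$ gives the equation required in (2).

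Finally, the series $\tilde z^{(l)}$ with $l\leq a^*$ involve only $x_1,\ldots,x_{a^*}$. We have divided only by $\tilde z''$ and $\tau$, whose leading coefficients are units of $\cA$. The computation therefore specializes to $\cE$.
\end{proof}

\section{Main theorem}
\label{mainsec}

The heart of the proof is the following independence statement. For a single Poincar\'e function it amounts to Ritt's theorem on differential transcendence~\cite{Ritt}.

\begin{prop}
\label{indep}
Let $h$ be a height on $F$ and let $f_1,\ldots,f_n\in k(z)$ be non-exceptional. Suppose that $u_i$ has a history for $f_i$ in $F$ and that $0<h(u_i)<\infty$. If the $u_i$ are pairwise algebraically independent over $k$, then they and all their derivatives are algebraically independent over $F^0$.
\end{prop}

\begin{proof}
Suppose not. Then one of them, $u$, is differentially algebraic over the differential field $k\langle v_1,\ldots,v_s\rangle$, where the $v_i$ are differentially independent over $k$ and are chosen from $F^0$ and the other $u_j$. The element $u$ is transcendental over each $k(v_i)$, by hypothesis or by Lemma~\ref{siu}.

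Let $f$, of degree $d$, be the map belonging to $u$, and let $(z_m)$ be the history. Take $c_0,q_0,e,\eps$ from Lemma~\ref{uneven}, with $\eps=1$ if $P$ is infinite. If $P$ is finite, Thurston's rigidity theorem~\cite{DH} allows us to change coordinates so that $f,c_0,q_0$ are defined over $\Qbar$.

\emph{The fields.} Let $\rho$ be least such that $u^{(\rho)}$ is algebraic over the field generated by $k\langle v_1,\ldots,v_s\rangle$ and the $u^{(j)}$ with $j<\rho$. In the notation of Lemma~\ref{transfer}, put
$$a_0=\rho+1,\qquad a_{j+1}=a_j^*+1,\qquad\bar a=a_{2s+3}.$$
Choose $b\geq1$ such that $u,\ldots,u^{(\bar a)}$ are algebraic over the field generated over $k$ by the $u^{(j)}$ with $j<\rho$ and the $v_i^{(j)}$ with $j<b$. Let
$$T^0=\{u^{(j)}:j\leq\bar a\}\cup\{v_i^{(j)}:j\leq b\},\qquad E_0=k(T^0).$$
By Lemma~\ref{disjoint}, after replacing $u$ by a term of its history, we may assume that each $z_m$ has degree $d^m$ over $E_0\Omega_1\cdots\Omega_s$. This replacement does not affect $\rho$ or $b$.

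Now let $m$ be large and put $D=d^m$, $g=f^{\circ m}$ and $z=z_m$. All implied constants below are independent of $m$. If $v_i\in F^0$, put $y_i=v_i$. Otherwise let $y_i$ be the first term of the history of $v_i$ with $[k(y_i):k(v_i)]\geq D$. Put
\begin{gather*}
E_1=E_0(y_1,\ldots,y_s),\qquad E=E_1(z),\\
T_a=\{z^{(j)}:j\leq a\}\cup\{y_i^{(j)}:j\leq b\}\qquad(a\leq\bar a).
\end{gather*}
By~\eqref{chain}, we have $E=k(T_{\bar a})$, and $y_i^{(j)}\in E_1$ for $j\leq b$. The equation $g(Z)=u$ is irreducible over $E_1$. The transcendence degree $r$ of $E$ does not depend on $m$. By (H2) and (H3),
\begin{equation}
\label{small}
h(t)\ll h(u)/D=h(z)\qquad(t\in T_{\bar a}).
\end{equation}

The $y_i^{(b)}$ are algebraically independent over the field generated by the other elements of $T_{\bar a}$, and $\delta$ maps that field into $E$. We may therefore redefine $\delta y_i^{(b)}=0$, keeping its other values on $k\cup T_{\bar a}$. From now on $\delta$ is this derivation of $E$. It preserves $E_1$.

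\emph{An upper bound.} We claim that
\begin{equation}
\label{upper}
\Delta(T_{\bar a})\ll D^{s+1}.
\end{equation}
By~\eqref{chain} and induction, $z^{(j)}$ is a fixed polynomial in $u',\ldots,u^{(j)}$ and boundedly many rational functions $R(z)$ of degree $\ll D$. For every $(r-1)$-tuple $A$, these satisfy $[A,R(z)]=\deg(R)[A,z]\ll[A,u]$. The same applies to the $y_i$. By Lemma~\ref{compare}, then, $[A,t]\ll\sum_{t_0\in T^0}[A,t_0]$ for $t\in T_{\bar a}$. Exchanging the members of a basis one at a time gives
$$\Delta(T_{\bar a})\ll\Delta_E(T^0)=[E:E_0]\,\Delta_{E_0}(T^0)\ll D^{s+1}.$$

Since $T_{a_0}$ contains a transcendence basis, $\Delta(T_{a_0})\geq1$. To contradict~\eqref{upper} it is thus enough to prove, for each $a\in\{a_0,\ldots,a_{2s+2}\}$, that
\begin{equation}
\label{gain}
\Delta^*:=\Delta(T_{a^*+1})\gg\sqrt D\,\Delta(T_a).
\end{equation}

\emph{An auxiliary function.} Taking iterated preimages of $c_0$ and $q_0$ and discarding $\infty$, we get sets $\cC,\cQ\subseteq k$ of size $\asymp D$. They lie in a single fibre of $g$, and the local degree of $g$ is $e$ on $\cC$ and $\eps$ on $\cQ$. There is a polynomial $\Psi\in k[Z_0,Z_1]$ of degree $\ll\sqrt D$ which vanishes at $(c,c')$ for all $c\in\cC\cup\cQ$ and for which $\psi:=\Psi(z,z')\neq0$. Indeed, if $P$ is infinite, count coefficients and apply Lemma~\ref{firstorder} to $z$. If $P$ is finite, take $\Psi=Z_1$ and use (H3). For a valuation $w$ trivial on $k$ and $c\in\cC\cup\cQ$,
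\begin{equation}
\label{psi}
w^+(\psi)\geq\min\bigl(w^+(z-c),w^+(z'-c')\bigr).
\end{equation}
Also, for every $(r-1)$-tuple $A$,
\begin{equation}
\label{psideg}
[A,\psi]\ll\sqrt D\,([A,z]+[A,z']).
\end{equation}

\emph{Good places.} Apply Lemma~\ref{siu} to $z$ and a basis $B\subseteq T_a$ with $[B]=\Delta(T_a)$. By~\eqref{small}, we obtain an $(r-1)$-tuple $A$ from $T_a$ with
$$\Lambda:=[A,z]\gg\Delta(T_a).$$
Consider the places $w$ of $E/k(A)$ which lie \emph{over} some $c\in\cC$, in the sense that $w(z-c)>0$. Give such a place the weight $w(z-c)\deg w$, so that the total weight over each $c$ is $\Lambda$. Call $w$ \emph{good} if all elements of $T_{a^*}$ are integral at $w$ and $w(z'-c')=0$. Otherwise call it \emph{bad}.

Let $w$ be bad, and let $\mu_w\geq0$ be the largest order of a pole at $w$ of an element of $T_{a^*+1}$. Either some $t\in T_{a^*}$ has a pole, or $t=z'-c'$ has a zero. In both cases $w(t)\neq0$ and $w(t'/t)\geq-\mu_w-w^+(z'-c')$. By Lemma~\ref{euler} the same inequality holds with $z-c$ in place of $t$. Hence $w(z-c)\leq\mu_w+2w^+(z'-c')$, and then by~\eqref{psi}
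$$w(z-c)\leq\mu_w+2w^+(\psi).$$
By~\eqref{degree} and~\eqref{psideg}, the total weight of all bad places is $\ll\sqrt D\Delta^*$. If bad places carry at least half of the weight over every $c\in\cC$, then $D\Lambda\ll\sqrt D\Delta^*$, which gives~\eqref{gain}. So we may fix $c\in\cC$ over which the good places have weight at least $\Lambda/2$.

\emph{Moving the good places.} Let $w$ be a good place over $c$ and let $q\in\cQ$. Let $\cE$ be obtained from the completion of $E$ at $w$ by adjoining $\eps$-th roots of $z-c$ and $z'-c'$. It has degree at most $e\eps^2$ over the completion of $E_1$, and $\delta$ extends continuously to it. Take $\tilde z\in\cE$ from Lemma~\ref{transfer}. Since $g(Z)=u$ is irreducible over $E_1$, there is an $E_1$-embedding $\iota:E\to\cE$ with $\iota(z)=\tilde z$. It commutes with $\delta$ because $E/E_1$ is algebraic. Let $\tilde w$ be the normalized valuation of $E$ induced by $\iota$, and put
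$$\tilde T=\{R_j(z',\ldots,z^{(a^*)}):1\leq j\leq a\}\cup\{y_i^{(j)}:j\leq b\}\subseteq E.$$
This set is independent of $w$ and $q$, and its elements are integral at $\tilde w$.

The ramification indices and residue degrees of $\cE$ over both $w$ and $\tilde w$ are bounded. So Lemma~\ref{transfer}(1) and~\eqref{psi} give $\tilde w(\psi)\gg w(z-c)$. The tuple $A$ consists of some of the $y_i^{(j)}$ and some of $z',\ldots,z^{(a)}$. Hence Lemma~\ref{transfer}(2), together with repeated use of Lemma~\ref{compare} in the residue field $\kappa$ of $\cE$, gives
$$\deg w\leq\Delta_\kappa(A)\ll\Delta_\kappa(\iota\tilde T)\ll\Delta_{E_{\tilde w}}(\tilde T),$$
where elements stand for their residues. In other words, for some $(r-1)$-tuple $\tilde A$ from $\tilde T$, the valuation $\tilde w$ is a place of $E/k(\tilde A)$ of degree $\gg\deg w$.

The valuation $\tilde w$ determines $q$ and the restriction of $w$ to $E_1$, so it arises from at most $e$ pairs $(w,q)$. There are boundedly many tuples $\tilde A$. Summing over all pairs $(w,q)$ and using~\eqref{degree}, \eqref{psideg} and Lemma~\ref{compare}, we get
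$$D\Lambda\ll\sum_{\tilde A}[\tilde A,\psi]\ll\sqrt D\,\Delta(\tilde T\cup\{z,z'\})\ll\sqrt D\,\Delta^*.$$
This proves~\eqref{gain}.
\end{proof}

It remains to identify the relations between two coordinates. Write $\mu_f$ for the measure of maximal entropy of $f\in\CC(z)$. It has continuous potentials and no atoms, its support is the Julia set $J_f$, and $f^*\mu_f=\deg(f)\mu_f$. We use three results about non-exceptional maps $f$ and $g$.
\begin{itemize}
\item (Levin~\cite{Le}; see also~\cite[\S2]{GNY}.) On a disc centred at a point of $J_g$, a normal family of meromorphic functions $H$ with $H^*\mu_g=\mu_g$ and with no constant limit is finite.
\item (Pakovich~\cite[Theorem 3.4]{Pa20}; see~\cite[Corollary 1.1]{Pa26}.) Let $\varphi$ be a nonconstant map from a compact Riemann surface to $\PP^1$. If its fibre products with the $f^{\circ a}$ are all irreducible and of bounded genus, then $\deg\varphi$ is at most a constant $n_f$ depending only on $f$.
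\item (Ghioca, Nguyen and Ye~\cite[Theorem 1.1]{GNY}.) An irreducible curve in $\PP^1\times\PP^1$ with nonconstant coordinates which contains infinitely many preperiodic points of $(f,g)$ is preperiodic under some $(f^{\circ\ell_1},g^{\circ\ell_2})$ with $\ell_1,\ell_2\geq1$ and $\deg f^{\circ\ell_1}=\deg g^{\circ\ell_2}$.
\end{itemize}
The genus of a curve, and measures on it, refer to its normalization.

\begin{lem}
\label{finite}
Let $f,g\in\CC(z)$ be non-exceptional and $\kappa>0$. There are only finitely many irreducible curves $W\subseteq\PP^1\times\PP^1$ of genus at most one, with nonconstant projections $\pi_1,\pi_2$, on which $\pi_2^*\mu_g=\kappa\,\pi_1^*\mu_f$.
\end{lem}

\begin{proof}
Fix five disjoint discs centred on $J_f$. The total ramification of $\pi_1$ is at most $2\deg\pi_1$, and a disc over which $\pi_1$ has no section accounts for at least $\frac12\deg\pi_1$. So $W$ contains the graph of a meromorphic function $H$ on one of the discs, with $H^*\mu_g=\kappa\mu_f$.

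The functions with this property form a normal family. Otherwise Zalcman's rescaling lemma would give a nonconstant meromorphic $\varphi$ on $\CC$ with $\varphi^*\mu_g=0$, and $\varphi$ would omit $J_g$. The equation $H^*\mu_g=\kappa\mu_f$ passes to limits, so no limit is constant. If there were infinitely many such $H$ on one disc, then composing them with a local inverse of one of them would contradict Levin's theorem.
\end{proof}

\begin{prop}
\label{curves}
Let $f_i\in\CC(z)$, $i\in I$, be non-exceptional. Let $u_i\notin\CC$ have histories $(z_{i,a})_a$ such that each field $\CC(z_{i,a}:i\in I)$ has transcendence degree one and genus at most one. Then the locus $Y$ of $(u_i)_{i\in I}$ is a periodic curve.
\end{prop}

\begin{proof}
There is nothing to prove if $|I|=1$. Consider first two maps $f,g$, with histories $(z_a)$ and $(y_b)$. Let $Y_{a,b}$ be the locus of $(z_a,y_b)$, and let $\cF$ be the union of the fields $\CC(z_a,y_b)$. Every function field over $\CC$ inside $\cF$ has genus at most one. For fixed $b$ the degree $[\CC(z_a,y_b):\CC(z_a)]$ is eventually constant in $a$, and it is then at most $n_f$ by Pakovich's theorem. So $\cF$ is finite over $\bigcup_a\CC(z_a)$. We may therefore write
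$$\cF=E\otimes_{\CC(z_{a_0})}\bigcup_a\CC(z_a)$$
for some $a_0$ and some finite extension $E$ of $\CC(z_{a_0})$ containing $y_0$. Let $k_0\subseteq\CC$ be a finitely generated field over which $f$, $g$, the curve of $E$, and the functions $z_{a_0},y_0$ are defined.

Every $\sigma\in\operatorname{Aut}(\CC/k_0)$ extends to an automorphism of $\cF$ fixing $y_0$ and all the $z_a$. The locus $W_b$ of $(y_b,\sigma y_b)$ has genus at most one, and $(g,g)^{\circ b}$ maps it onto the diagonal. By Lemma~\ref{finite} with $\kappa=1$, the $W_b$ take finitely many values. As $(g,g)$ maps $W_{b+1}$ onto $W_b$, they are all periodic, and hence all equal to the diagonal. Thus $\sigma y_b=y_b$, and every $Y_{a,b}$ is defined over $k_0$.

We now follow an argument of~\cite{Pa26}. Let $\beta$ be periodic for $f$. For each $b$, take a large multiple $a$ of its period and a point $(\beta,\gamma_b)\in Y_{a,b}$. Then $\gamma_b$ has degree at most $n_f$ over $k_0(\beta)$, and $(\beta,g^{\circ b}(\gamma_b))\in Y$. The points $g^{\circ b}(\gamma_b)$ thus have a common value $\gamma$ for infinitely many $b$. For these $b$, the canonical heights of the $\gamma_b$ relative to a Moriwaki height are bounded. By the Northcott property~\cite{Mo} two of these $\gamma_b$ coincide, so $\gamma$ is periodic. Therefore $Y$ contains infinitely many periodic points, and it is preperiodic under some $(f^{\circ\ell_1},g^{\circ\ell_2})$ with equal degrees.

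On a periodic curve in the orbit of $Y$, both $\pi_1^*\mu_f$ and $\pi_2^*\mu_g$ are multiples of the measure of maximal entropy of the return map. Pulling back, we see that they are proportional, with one and the same constant, on all the curves $Y_{a\ell_1,a\ell_2}$. By Lemma~\ref{finite} these curves take finitely many values.

For general $I$, fix $i_0\in I$ and apply this to all pairs $(i_0,i)$, scaling the exponents so that $\ell_{i_0}$ is common to them. A curve with nonconstant coordinates is determined by these projections up to finitely many choices. So the loci of $(z_{i,a\ell_i})_{i\in I}$ take finitely many values as $a$ varies. Each is mapped onto the preceding one by $(f_i^{\circ\ell_i})_i$, and it follows that $Y$ is periodic.
\end{proof}

\begin{notation}
Let $K=\CC(t)$. For a finite extension $L$ of $K$ put $\gamma(L)=\operatorname{genus}(L)/[L:K]$. For $x\in\PP^1(L)$ let $h(x)$ be the degree of $x$, as a map from the curve of $L$ to $\PP^1$, divided by $[L:K]$. This is the Weil height on $\PP^1(\Kbar)$. A closed subset of $(\PP^1)^n$ has \emph{degree at most $N$} if it is defined by forms of multidegree $(N,\ldots,N)$. At most $(N+1)^n$ such forms are needed.
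\end{notation}

\begin{thm}
\label{main}
Let $f_1,\ldots,f_n$ be non-exceptional, put $\Phi=(f_1,\ldots,f_n)$, and let $N\geq1$.
\begin{enumerate}
\item[(a)] Suppose that the $f_i$ are defined over $\CC$. There are $m\in\NN$ and a finite set $\cY$ of periodic curves with the following property. If $X\subseteq(\PP^1)^n$ has degree at most $N$ and $y:\CC\to(\Phi^{\circ m})^{-1}(X)$ is holomorphic, then the image of $\Phi^{\circ m}\circ y$ lies in a special variety
$$\{b\}\times Y_1\times\cdots\times Y_s\subseteq X,\qquad Y_j\in\cY.$$
\item[(b)] Suppose that the $f_i$ are defined over $\Kbar$. There are $m\in\NN$, a constant $C$ and a finite set $\cY$ of periodic curves with the following property. Let $L/K$ be finite, and let $X$ be defined by forms of multidegree $(N,\ldots,N)$ whose coefficients lie in $L$ and have height at most $H$. If $y\in(\PP^1)^n(L)$ and $\Phi^{\circ m}(y)\in X$, then $\Phi^{\circ m}(y)$ lies in a special variety
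$$\{b\}\times Y_1\times\cdots\times Y_s\subseteq X,\qquad Y_j\in\cY,$$
where the coordinates of $b$ have height at most $C(1+H+\gamma(L))$.
\end{enumerate}
\end{thm}

\begin{proof}
We begin with (b). If it fails, choose a counterexample $(L_\iota,X_\iota,H_\iota,y_\iota)$ for each triple $\iota=(m,C,\cY)$, and put $x_\iota=\Phi^{\circ m}(y_\iota)$. The triples form a directed set. Fix an ultrafilter on it containing all final segments. Limits and the words ``almost all'' refer to this ultrafilter.

Let $k=\Kbar$. Inside the ultrapower of $\Kbar$, let $F$ consist of the classes of those families $(\xi_\iota)$ with $\xi_\iota\in L_\iota K_1$ for some finite $K_1/K$ independent of $\iota$. Give $F$ the derivation induced by $d/dt$. The $x_\iota$ define a point $x=(x_1,\ldots,x_n)$ over $F$, and the equations of the $X_\iota$ define a variety $X$ over $F$ containing $x$. Since $m\to\infty$, each $x_i$ has a history in $\PP^1(F)$.

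Put $\theta_\iota=1+H_\iota+\gamma(L_\iota)$, and let $I_0$ be the set of $i$ with $\lim h(x_{\iota,i})/\theta_\iota<\infty$. For $i\notin I_0$ define
$$h_i(\xi)=\lim h(\xi_\iota)/h(x_{\iota,i}).$$
This is a height on $F$. Indeed, (H1) and (H2) hold for $h$ up to bounded errors. Counting the poles of $d\xi$ and the zeros of $dt$ gives
$$h(d\xi/dt)\leq2h(\xi)+2\gamma(L)+2\qquad(\xi\in L),$$
and Castelnuovo's inequality gives $\gamma(LK_1)\leq\gamma(L)+O_{K_1}(1)$. These yield (H3).

Let $b=(x_i)_{i\in I_0}$, and let $F_1$ be the field generated over $k$ by $b$ and the coefficients of $X$. Each $h_i$ vanishes on $F_1$. The $x_i$ with $i\notin I_0$ are transcendental over $k$. Partition their indices into classes $I_1,\ldots,I_s$ under algebraic dependence over $k$, and let $Y_j$ be the locus over $k$ of $(x_i)_{i\in I_j}$. This is a curve.

The locus of the $a$-th terms of the histories of the $x_i$, $i\in I_j$, is also a curve. It has genus at most one. For on a curve of genus at least two over $K_1$, points over $L\supseteq K_1$ have height $O(1+\gamma(L))$ by~\cite{Vo}, and this would put $I_j$ inside $I_0$. Since $\Kbar$ is isomorphic to $\CC$ as a field, Proposition~\ref{curves} shows that $Y_j$ is periodic.

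Choose one index in each class. These indices are totally preordered by declaring $j\preceq i$ when $h_i(x_j)<\infty$, and if $j$ is strictly below $i$ then $h_i(x_j)=0$. Apply Proposition~\ref{indep}, with the height $h_i$, to the chosen coordinates equivalent to $x_i$ in this preorder. They are algebraically independent over the field generated by $F_1$ and the chosen coordinates strictly below them. So all $s$ chosen coordinates are algebraically independent over $F_1$.

It follows that $x$ is a generic point over $F_1$ of the irreducible variety $\{b\}\times Y_1\times\cdots\times Y_s$, which is therefore contained in $X$. By {\L}o\'s's theorem,
$$x_\iota\in\{b_\iota\}\times Y_1\times\cdots\times Y_s\subseteq X_\iota$$
for almost all $\iota$. For almost all $\iota=(m,C,\cY)$ we also have $Y_j\in\cY$ for every $j$, and the coordinates of $b_\iota$ have height at most $C\theta_\iota$. This contradicts the choice of the counterexamples.

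For (a), index the counterexamples by pairs $(m,\cY)$. Take $k=\CC$ and let $F$ be the ultrapower of the field of meromorphic functions on $\CC$, with its usual derivation. Let $I_0$ be the set of $i$ for which almost all $x_{\iota,i}$ are constant. Fix a second ultrafilter, on the radii $r>1$, containing the complements of all sets of finite measure. For $i\notin I_0$ put
$$h_i(\xi)=\lim_\iota\lim_r T(r,\xi_\iota)/T(r,x_{\iota,i}),$$
where $T$ is the Nevanlinna characteristic. Properties (H1) and (H2) hold for $T$ up to $O(1)$. The lemma on the logarithmic derivative gives $T(r,\xi')\leq(2+o(1))T(r,\xi)+O(1)$ outside a set of finite measure~\cite{Hay}, whence (H3). The rest of the proof is the same, with Picard's theorem in place of~\cite{Vo}.
\end{proof}

\begin{cor}
\label{lang}
With $\Phi$ as in Theorem~\ref{main}, let $X\subseteq(\PP^1)^n$ be irreducible. Suppose that, for no partition of the coordinates, $X$ is a product $Y\times X_1$ with $Y$ a periodic curve. Then there is a proper closed subset $Z\subsetneq X$ such that the following hold for all large $m$.
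\begin{enumerate}
\item[(a)] Over $\CC$, every nonconstant entire curve in $(\Phi^{\circ m})^{-1}(X)$ lies in the nowhere dense closed subset $(\Phi^{\circ m})^{-1}(Z)$.
\item[(b)] Over $\Kbar$, the points of $(\Phi^{\circ m})^{-1}(X\smallsetminus Z)$ over a finite extension $L/K$ have height $O(1+\gamma(L))$, uniformly in $L$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $Z$ be the union over $Y\in\cY$ of the closed sets $Y\times\{p:Y\times\{p\}\subseteq X\}$. By hypothesis each is a proper subset of $X$. Apply the theorem, in case (b) after adjoining to $L$ the coefficients of $X$ and $\Phi$. The conclusions for one $m$ imply them for all larger $m$.
\end{proof}

\begin{Rk}
Neither hypothesis can be dropped. If $X=Y\times X_1$ with $Y$ periodic, then every iterated preimage of $X$ has a component covered by curves of genus at most one. If $f_1=f_2=f_3=z^2$, then the rational surface $x_3=x_1x_2$ is a component of each of its own iterated preimages.
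\end{Rk}

\begin{thm}
\label{orbits}
Let $f_1,\ldots,f_n\in\CC(z)$ be non-exceptional and $a_1,\ldots,a_n\in\PP^1(\CC)$. Suppose that no $(f_i,a_i)$ is conjugate to a pair defined over $\Qbar$. Then for every closed $X\subseteq(\PP^1)^n$ the set $S(X)$ is a finite union of cosets of submonoids of $\NN^n$.
\end{thm}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. If some $a_i$ is preperiodic, apply the inductive hypothesis to the fibres of $X$ over its finite orbit. So assume that all the orbits are infinite, and conjugate so that each begins with $0,1,\infty$. Then each $f_i$ has a transcendental coefficient.

All the data lie in the algebraic closure $k_1$ of a purely transcendental extension $\QQ(t_1,\ldots,t_r)$. Choose algebraically independent $\alpha_j,\beta_j\in\CC$ and embed $k_1$ in $\Kbar$ by $t_j\mapsto\alpha_j+\beta_jt$. For $\xi\in k_1$ we have $d\xi/dt=\sum\beta_j\,\partial\xi/\partial t_j$, and the $\beta_j$ are linearly independent over the image of $k_1$. So only algebraic numbers become constants, and no $(f_i,a_i)$ is conjugate over $\Kbar$ to a constant pair. The canonical height of $a_i$ over $K$ is therefore positive. This is clear if $f_i$ is conjugate to a constant map, and it is a theorem of Baker~\cite{Ba} otherwise. Thus $1+h(f_i^{\circ l}(a_i))\asymp d_i^l$, where $d_i=\deg f_i$.

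Apply Theorem~\ref{main}(b) over a field of definition $L$. If all $m_i$ exceed a suitable constant, then the point $(f_i^{\circ m_i}(a_i))_i$ has an $L$-rational preimage under $\Phi^{\circ m}$, and each of its coordinates has height too large to belong to $b$. If this point is in $X$, it therefore lies in one of finitely many products $Y_1\times\cdots\times Y_s\subseteq X$ of periodic curves. So $S(X)$ is the union of the corresponding sets $S(Y_1)\times\cdots\times S(Y_s)$ and finitely many slices on which one $m_i$ is fixed. The slices are covered by induction.

Finally, let $Y$ be a periodic curve with exponents $\ell=(\ell_i)$. Then $S(Y)+\ell\subseteq S(Y)$. The numbers $d_i^{\ell_i}$ all equal the degree of the induced self-map of $Y$. The heights of the coordinates are comparable on $Y$, so the differences $m_i/\ell_i-m_j/\ell_j$ are bounded on $S(Y)$. Hence $S(Y)$ meets only finitely many cosets of $\ZZ\ell$, and it meets each of them in a coset of $\NN\ell$.
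\end{proof}

\section{Concluding speculations}

Two extensions would be desirable, and the present argument gives neither.

The first is to number fields. One expects Theorem~\ref{main}(b) to hold for the rational points over a fixed number field. The proof of Theorem~\ref{orbits} would then answer Question~\ref{HR} for non-exceptional maps and points over $\Qbar$. Lemmas~\ref{siu} and~\ref{disjoint} and Proposition~\ref{curves} remain available there, but we know no substitute for the derivation. Even over function fields, our use of ultraproducts leaves $m$ and $\cY$ without explicit bounds.

The second is to polarized endomorphisms which do not split, where the points $c$ and $q$ must be replaced by hypersurfaces. Two steps then need new ideas. The analogue of Lemma~\ref{disjoint} asks how the iterated preimages of a subvariety break into components. Moreover, the passage from $c$ to $q$ in Lemma~\ref{transfer} has coefficients which vary along the hypersurface, so its complexity is no longer bounded. Overcoming these difficulties would give an approach to the dynamical Mordell-Lang conjecture for endomorphisms of $\PP^n$ over function fields which does not depend on interpolating the orbit.

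\end{document}
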